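\documentclass[11pt,reqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\sS}{\mathsf S}
\newcommand{\sT}{\mathsf T}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}

\title{\bf The anomalous dynamical exponent of the long-range quantum Ising chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the long-range quantum Ising chain, spins on $\Z$ are placed in a transverse field and interact through ferromagnetic couplings decaying like $|x-y|^{-1-\alpha}$. The critical behaviour of the ground state is predicted to change at $\alpha=2/3$. Below this value it should be mean-field, with dynamical exponent $z=\alpha/2$. Above it, the critical point should be interacting and $z$ should be strictly larger than $\alpha/2$.

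We prove these predictions for a family of spread-out chains with $\eps=\frac32\alpha-1$ close to zero. For $\eps>0$ we show that the susceptibility exponent is $1+\eps/2$ up to an error $O(\eps^{1+c})$, that hyperscaling holds, and that $z=\alpha/2+\kappa\eps^2$ up to an error $O(\eps^{2+c})$ for an explicit constant $\kappa>0$. For $\eps=0$ we determine the logarithmic corrections to the susceptibility and the gap, and for $\eps<0$ we obtain mean-field behaviour. The proof turns on the interaction one scale at a time and closes the resulting system of differential equations using the signs of the Ursell functions.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Quantum critical points with long-range interactions}

As a quantum system at zero temperature approaches a continuous phase transition, its correlation length $\xi$ diverges and its energy gap $\Delta$ closes. These quantities are expected to be related by a power law $\Delta\approx\xi^{-z}$, where $z$ is the \emph{dynamical exponent}. For the Ising model in a transverse field with short-range interactions, space and imaginary time should become interchangeable on large scales, so that $z=1$. No such symmetry is available when the interaction decays like $|x-y|^{-1-\alpha}$, and $z$ has to be computed. Chains of this kind can be realized with trapped ions and have been studied extensively; see \cite{review} for a survey.

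The predicted phase diagram goes back to Dutta and Bhattacharjee \cite{DB} and was developed further in \cite{MGFG,DTR,BGL}. For $\alpha<2/3$ the critical point should be described by the Gaussian field with propagator $(|k|^\alpha+\omega^2)^{-1}$, so that $z=\alpha/2$. At $\alpha=2/3$ there should be logarithmic corrections. For slightly larger $\alpha$ the transition should be governed by an interacting fixed point of Wilson--Fisher type \cite{WF}. The non-analytic term $|k|^\alpha$ is not renormalized at this fixed point, but the term $\omega^2$ is, and it acquires an \emph{anomalous dimension} at two-loop order. Consequently $z$ should exceed $\alpha/2$ by an amount of order $(\alpha-2/3)^2$.

The rigorous results on the quantum model that we know of concern the mean-field side of this picture. Bj\"ornberg \cite{Bj} proved an infrared bound for the nearest-neighbour model and deduced that the susceptibility exponent is $1$ in three or more dimensions, with bounds on the logarithmic correction in dimension three. Infrared bounds also give mean-field behaviour for classical long-range Ising models; see \cite{AF,Panis}. On the interacting side, Wilson--Fisher fixed points have been constructed for the classical long-range $\varphi^4$ model at weak coupling \cite{BMS,Abd}, and Slade \cite{Slade} computed the susceptibility exponent of that model to first order. In the classical long-range setting, however, the spin has no anomalous dimension \cite{LSW}, so the effect responsible for $z>\alpha/2$ does not arise there.

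In this paper we establish the predicted behaviour at $\alpha=2/3$ and on both sides of it for a family of spin-$1/2$ chains. In particular, we compute the anomalous part of $z$ to leading order.

\medskip
\noindent\textbf{Asymptotic notation.} The symbols $\preceq$, $\asymp$ and $O(\cdot)$ hide positive constants, and $c,C$ are positive constants that may change from line to line. These constants are absolute unless we say otherwise, and subscripts indicate further dependence. A term $O(\cdot)$ may have either sign.

\subsection{Definition of the model}

For $r\geq1$ let $D_r(x)=\tanh(1/2r)e^{-|x|/r}$, which is a probability distribution on $\Z$. Given $0<\alpha<1$ and $L\geq1$, define the \textbf{spread-out power-law kernel}
\begin{equation}\label{eq:kernel}
J(x)=\alpha L^\alpha\int_L^\infty r^{-1-\alpha}D_r(x)\,dr .
\end{equation}
It has total mass $1$, is of order $1/L$ for $|x|\leq L$, and is asymptotic to a constant multiple of $|x|^{-1-\alpha}$. The \textbf{long-range quantum Ising chain} with coupling $\lambda>0$ has Hamiltonian
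\[
-\frac\lambda2\sum_{x,y}J(x-y)\,\sigma^{(3)}_x\sigma^{(3)}_y-\sum_x\sigma^{(1)}_x,
\]
where $\sigma^{(1)}$ and $\sigma^{(3)}$ are Pauli matrices. The terms with $x=y$ contribute only a constant.

The imaginary-time correlations of $\sigma^{(3)}$ in the ground state are the moments of a random field $\sigma:\Z\times\R\to\{-1,1\}$, recalled in Section~\ref{sec:background}. We write $\int dy$ for summation over $x$ and integration over $t$, where $y=(x,t)$. Let $G(y)=\langle\sigma(0)\sigma(y)\rangle$ be the two-point function. The \textbf{susceptibility} and the \textbf{critical point} are
\[
\chi(\lambda)=\int G(y)\,dy\qquad\text{and}\qquad\lambda_c=\sup\{\lambda:\chi(\lambda)<\infty\}.
\]
For $\lambda<\lambda_c$ we define the \textbf{gap} and the \textbf{correlation length} by
\[
\Delta(\lambda)=-\lim_{t\to\infty}\frac1t\log\sum_xG(x,t),\qquad
\xi(\lambda)=\min\Bigl\{R\geq1:\sum_{|x|\leq R}\int G(x,t)\,dt\geq\frac{\chi(\lambda)}2\Bigr\}.
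\]
We use a median for $\xi$ because $G$ does not decay exponentially in space. Finally, the \textbf{nonlinear susceptibility} $\chi_4(\lambda)$ is minus the integral over $y_2,y_3,y_4$ of the joint cumulant of $\sigma(0),\sigma(y_2),\sigma(y_3),\sigma(y_4)$.

\subsection{Statement of results}

Throughout the paper we write
\[
\eps=\frac{3\alpha}2-1\qquad\text{and}\qquad
I=\int_0^1\frac{ds}{(s(1-s))^{1/3}\bigl(1+s^{1/3}+(1-s)^{1/3}\bigr)^3}\approx0.14 .
\]
Our main theorem concerns the interacting regime.

\begin{theorem}[Non-mean-field exponents]\label{thm:main}
There are positive constants $\eps_0$, $L_0$, $c$ and $C$ such that if $L\geq L_0$ and $0<\eps\leq\eps_0$ then $0<\lambda_c<\infty$ and
\begin{align}
\limsup_{\lambda\uparrow\lambda_c}\left|\frac{\log(1/\Delta)}{\log\xi}-\frac\alpha2-\frac{2I}9\eps^2\right|&\leq C\eps^{2+c},\label{eq:z}\\
\limsup_{\lambda\uparrow\lambda_c}\left|\frac{\log\chi}{|\log(\lambda_c-\lambda)|}-1-\frac\eps2\right|&\leq C\eps^{1+c}.\label{eq:gamma}
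\end{align}
Moreover, $\chi\asymp_{L,\eps}\xi^\alpha$ and $\chi_4\asymp_{L,\eps}\chi^2\xi/\Delta$ as $\lambda\uparrow\lambda_c$.
\end{theorem}

The last estimate is the \emph{hyperscaling relation}. Since $\xi/\Delta$ is the space-time correlation volume, it says that the renormalized coupling constant stays bounded away from zero. Our second theorem describes the threshold itself and the mean-field side.

\begin{theorem}[Logarithmic corrections and mean-field behaviour]\label{thm:log}
Let $L\geq L_0$ and $-\eps_0\leq\eps\leq0$. Then $0<\lambda_c<\infty$, and the following estimates hold as $h=\lambda_c-\lambda\downarrow0$, with implicit constants depending on $L$ and $\eps$.
\begin{enumerate}
\item If $\eps=0$ then $\chi\asymp h^{-1}|\log h|^{1/3}$, $\;\Delta\asymp h^{1/2}|\log h|^{-1/6}$ and $\chi_4\asymp\chi^4/|\log h|$.
\item If $\eps<0$ then $\chi\asymp h^{-1}$, $\;\Delta\asymp h^{1/2}$ and $\chi_4\asymp\chi^4$.
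\end{enumerate}
In both cases $\chi\asymp\xi^\alpha$ and $\Delta\asymp\xi^{-\alpha/2}$.
\end{theorem}

\begin{remark}
Theorem~\ref{thm:main} locates all limit points of the two ratios precisely enough to separate them from their mean-field values. We do not prove that the ratios converge. We also need $L$ to be large, so the unmodified kernel $|x|^{-1-\alpha}$ is not covered. The leading coefficients in \eqref{eq:z} and \eqref{eq:gamma} do not depend on $L$, as universality predicts.
\end{remark}

\subsection{The method and its relation to other approaches}

We truncate the integral \eqref{eq:kernel} at a scale $r$ and differentiate with respect to $r$. We take this device from Hutchcroft's work on long-range percolation \cite{Hut}, along with the idea of solving the resulting Riccati equation for the susceptibility backwards from large scales. For a spin system it produces an infinite hierarchy of equations for the Ursell functions, of the type introduced by Polchinski \cite{Pol}. The usual difficulty with such a hierarchy is that the equation for the $n$-point function involves the $(n+2)$-point function.

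In our setting every truncated model is a ferromagnet. By theorems of Shlosman \cite{Sh} and of Camia, Jiang and Newman \cite{CJN}, the $(n+2)$-point term therefore has a favourable sign, both in the hierarchy and in its derivative with respect to $\lambda$. Discarding this term gives upper bounds of the correct order in terms of the running coupling constant (Section~\ref{sec:apriori}). These bounds control the remainders in a two-loop computation (Section~\ref{sec:loops}), and the theorems then follow from three scalar differential equations (Section~\ref{sec:proofs}). No cluster expansion or separate treatment of large fields is needed. The use of correlation inequalities to truncate perturbation theory has a precedent in the skeleton inequalities of Brydges, Fr\"ohlich and Sokal \cite{BFS}.

\section{Background}\label{sec:background}

\subsection{The space-time Ising model}

Let $\mathsf J\geq0$ be a symmetric summable kernel on $\Z$. For $x$ in a finite interval, take independent stationary processes $\sigma(x,\cdot)$ on a finite time interval, each changing sign at rate $1$. Weight their law by
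\[
\exp\Bigl[\frac12\sum_{x,x'}\mathsf J(x-x')\int\sigma(x,t)\sigma(x',t)\,dt\Bigr].
\]
By the Griffiths inequalities, the moments of this measure increase with the kernel and with the two intervals. The infinite-volume limit with $\mathsf J=\lambda J$ is the field $\sigma$ of the introduction; see \cite{BG,Bj}.

For even $n$, let $u_n(y_1,\dots,y_n)$ be $(-1)^{n/2-1}$ times the joint cumulant of $\sigma(y_1),\dots,\sigma(y_n)$, so that $u_2=G$. For a translation-invariant function $f$ of $n$ points we write $\bar f$ for its integral over all points but the first. We write $\hat f(p_1,\dots,p_n)$ for its Fourier transform, where $p_i=(k_i,\omega_i)$ and $\sum p_i=0$.

Each finite-volume measure is a limit of classical Ising ferromagnets obtained by discretizing time. It therefore inherits the following properties.

\medskip
\noindent\textbf{Signs of Ursell functions.} Every $u_n$ is non-negative \cite{Sh} and is an increasing function of each coupling \cite{CJN}. The case $u_4\geq0$ gives the Lebowitz bound $\partial_\lambda\chi\leq\chi^2$. Since $\chi(0)=1$, this implies in the usual way that $\lambda_c\geq1$, and that $\chi(\lambda)\to\infty$ as $\lambda\uparrow\lambda_c$ if $\lambda_c<\infty$.

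\medskip
\noindent\textbf{Dependence on time.} For each $x$, the function $G(x,t)$ is decreasing in $|t|$ \cite{MMS}. When $\chi<\infty$, the spectral theorem shows that $\sum_xG(x,t)$ is a mixture of the functions $e^{-E|t|}$ with $E>0$. We also have $\hat G\geq0$, since $G$ is a covariance.

\medskip
\noindent\textbf{The infrared bound.} The kernel \eqref{eq:kernel} is a mixture of exponentials and is therefore reflection positive. Hence $\hat G(k,0)\preceq[\lambda(1-\hat J(k))]^{-1}$ for $\lambda<\lambda_c$ \cite{FILS}. From now on $\alpha$ is close to $2/3$. We have $\hat D_r(k)\asymp(1+r^2k^2)^{-1}$ and $1-\hat J(k)\succeq\min\{1,L|k|\}^\alpha$, so that
\begin{equation}\label{eq:IR}
\sum_xe^{-|x|/r}\int G(x,t)\,dt\asymp r\int\hat D_r(k)\hat G(k,0)\,dk\preceq\lambda^{-1}(r/L)^\alpha
\end{equation}
for all $r\geq L$ and $\lambda<\lambda_c$.

\medskip
\noindent\textbf{Subcritical decay.} If $\mathsf J$ has exponential tails and $\chi<\infty$, then $G$ decays exponentially by the Simon--Lieb inequality \cite{Lieb}. The covariance of two products of spins is bounded by the sum of the two-point functions between them \cite{Leb}. It follows that every $u_n$ decays exponentially in the diameter of its arguments, uniformly in the volume and locally uniformly in the parameters. We use this only qualitatively, to justify differentiating in infinite volume and to see that the norms below are finite and continuous.

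\subsection{The flow equations}

Fix $\lambda<\lambda_c$. For $\ell\geq0$ let $r=r_\ell=Le^\ell$, and let $\mathsf J_\ell$ be $\lambda$ times the kernel obtained by stopping the integral \eqref{eq:kernel} at $r$. A dot denotes a derivative in $\ell$, so that
\[
\dot{\mathsf J}=\alpha TD_r,\qquad\text{where }T=\lambda e^{-\alpha\ell}
\]
is the total coupling that has not yet been turned on. In convolutions we regard $\dot{\mathsf J}$ as a measure supported on $\{t=0\}$. From now on $G$, $u_n$ and $\chi$ refer to the kernel $\mathsf J_\ell$, with a subscript showing the scale when necessary. Quantities for the full model carry the argument $\lambda$, as in $\chi(\lambda)$. At $\ell=0$ the sites are independent and $G(x,t)=\mathbf 1(x=0)e^{-2|t|}$.

For symmetric translation-invariant functions $f$ and $f'$, define
\begin{align*}
(f\bullet f')(Y)&=\sum_{Y=Y_1\sqcup Y_2}\ \sum_{a,a'}\dot{\mathsf J}(a-a')\int f(Y_1,(a,t))\,f'(Y_2,(a',t))\,dt,\\
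\cL f(Y)&=\frac12\sum_{a,a'}\dot{\mathsf J}(a-a')\int f(Y,(a,t),(a',t))\,dt,
\end{align*}
where the first sum runs over ordered partitions of the arguments into sets of the appropriate sizes. Let $\cA f=G\bullet f$. This is the sum over $i$ of the convolutions of $f$ with $\dot{\mathsf J}*G$ in its $i$th argument.

The derivative of a cumulant with respect to a coupling is its joint cumulant with the corresponding product of two spins. Expanding this product gives $\dot u_n=\frac12\sum_{m+m'=n+2}u_m\bullet u_{m'}-\cL u_{n+2}$. Writing $H=G*\dot{\mathsf J}*G$, the first four equations are
\begin{equation}\label{eq:uflow}
\begin{aligned}
\dot G&=H-\cL u_4,&\dot u_6&=\cA u_6+\tfrac12u_4\bullet u_4-\cL u_8,\\
\dot u_4&=\cA u_4-\cL u_6,\qquad&\dot u_8&=\cA u_8+u_4\bullet u_6-\cL u_{10}.
\end{aligned}
\end{equation}

To follow the dependence on $\lambda$ we put $v_n=\lambda\partial_\lambda u_n+\frac n2u_n$, which is non-negative. The functions $\lambda^{n/2}u_n$ satisfy equations that do not contain $\lambda$. Hence the $v_n$ solve the linearization of \eqref{eq:uflow}:
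\begin{equation}\label{eq:vflow}
\begin{gathered}
\dot v_2=\cA v_2-\cL v_4,\qquad\dot v_4=\cA v_4+v_2\bullet u_4-\cL v_6,\\
\dot v_6=\cA v_6+v_2\bullet u_6+v_4\bullet u_4-\cL v_8 .
\end{gathered}
\end{equation}
Note that $\bar v_2=\partial_\lambda(\lambda\chi)$. In each of these seven equations, deleting the term containing $\cL$ gives an upper bound.

Finally, we define the correlation time $\tau$, the running coupling constant $g$, and two parameters measuring the distance from criticality:
\[
\tau^2=\frac1{2\chi}\int t^2G(y)\,dy,\qquad g=\frac{\bar u_4}{\chi^2r\tau},\qquad\theta=T\chi,\qquad b=\alpha\theta .
\]
At $\ell=0$ we have $\chi=1$, $\tau=1/2$, $\theta=\lambda$ and $g\asymp1/L$.

\section{A priori estimates}\label{sec:apriori}

In this section we show that the Ursell functions have the orders of magnitude suggested by tree diagrams for as long as $g$ is small.

At scale $\ell$ we measure distances by $|y|_\ell=|x|/r+|t|/\tau$. We write $\langle y\rangle=1+|y|_\ell$, and $\langle Y\rangle$ for one plus the diameter of a tuple $Y$. For a translation-invariant function of $n$ points, let
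\[
\|f\|=\|f\|_\ell=\tau^{n-1}\sup_{t_1,\dots,t_n}\ \sum_{x_2,\dots,x_n}\langle Y\rangle^P|f(Y)|.
\]
We use a supremum in time because $\cL$ evaluates its argument at equal times. We always have $n\leq8$ and $14\leq P\leq20$, so the integral of $\langle Y\rangle^4|f(Y)|$ over all points but the first is $O(\|f\|)$. Moreover,
\begin{equation}\label{eq:algebra}
\|f\bullet f'\|\preceq T\|f\|\,\|f'\|\qquad\text{and}\qquad\|\cL f\|\preceq\frac T{r\tau}\|f\|,
\end{equation}
where in the second estimate the norm on the left has exponent $P-2$.

To prove the first estimate, bound $\langle Y\rangle^P$ by a constant times the sum of the weights of the three factors. In each term one of $f,f'$ carries no weight and can be integrated over $t$. The same argument shows that the norm of a tree diagram built from two-point functions is at most a constant times the product of their norms. To prove the second estimate, use $D_r\leq1/r$ and spend two powers of the weight on the integral over $t$.

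We begin with $P=20$ and lower $P$ by two whenever $\cL$ is estimated. This happens at most three times in succession, and we suppress $P$ from the notation.

\begin{prop}[Tree bounds]\label{prop:apriori}
There is a constant $g_0>0$ with the following property. If $b\leq3/4$ and $g\leq g_0$ throughout $[0,\ell_1]$, then on this interval
\[
\|u_n\|\preceq\chi\,(\bar u_4/\chi)^{n/2-1}\quad(n\leq8),\qquad\|v_n\|\preceq\bar v_2\,(\bar u_4/\chi)^{n/2-1}\quad(n\leq6).
\]
Moreover, the logarithmic derivatives of $\chi$, $\chi\tau^2$, $\bar u_4$ and $\bar v_2$ are
\begin{equation}\label{eq:rates}
b(1-e_1),\qquad b(2-e_2),\qquad b(4-e_3),\qquad b(2-e_4)
\end{equation}
respectively, where $0\leq e_i\preceq g$ and $e_i\leq1/100$.
\end{prop}

We take \eqref{eq:rates} as the definition of the $e_i$. They are non-negative by \eqref{eq:uflow} and \eqref{eq:vflow}. The next two lemmas are proved under the hypothesis
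\begin{equation}\label{eq:R}\tag{R}
b\leq3/4\quad\text{and}\quad e_1,\dots,e_4\leq1/100\quad\text{throughout }[0,\ell].
\end{equation}
For $s\leq\ell$ let $\rho=\rho_{s,\ell}=\exp\int_s^\ell b$. Under \eqref{eq:R} we have
\begin{equation}\label{eq:scales}
\rho^{0.49}\leq\frac{\tau_\ell}{\tau_s}\leq\rho^{0.51},\qquad|y|_\ell\leq\rho^{-0.49}|y|_s,\qquad\frac d{d\ell}\log\frac\chi\tau\geq0.48\,b .
\end{equation}

\subsection{The two-point function}

\begin{lemma}\label{lem:G}
Under \eqref{eq:R} we have $\int t^{2p}G\leq2^p(2p)!\,\chi\tau^{2p}$ and $\int\langle y\rangle^pG\preceq_p\chi$ for every integer $p\geq1$. Moreover, $\|G\|\preceq\chi$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:G}]
We use the inequality $\dot G\leq H$. Let $a_p=\int t^{2p}G/((2p)!\,\chi\tau^{2p})$. Then $a_0=a_1=1$, and every $a_p$ equals $1$ at $\ell=0$. The logarithmic derivative of $\chi\tau^{2p}$ is at least $b(1+0.99p)$, so
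\[
\dot a_p\leq b\Bigl(\sum_{i=1}^{p-1}a_ia_{p-i}-(0.99p-1)a_p\Bigr).
\]
This gives $a_2\leq1/0.98$, and $a_p\leq2^{p-1}$ by induction. Similarly, $\mu_p=\int|x|^pG/(\chi r^p)$ satisfies $\dot\mu_p\leq(1.01b-p)\mu_p+O_p(1)$ once the lower moments are bounded. Hence $\mu_p\preceq_p1$ by induction. This proves the moment bounds.

Next let $\phi(t)=\sum_xG(x,t)$. There is a positive random variable $E$ such that $\phi(t)/\chi$ is the expectation of $\frac12Ee^{-E|t|}$. The variable $(E\tau)^{-2}$ has mean $1$ and variance $a_2-1\leq0.021$. By Chebyshev's inequality, $E\tau\geq2$ has probability at most $0.04$, and therefore $\int_{|t|\leq\tau/40}\phi\leq\chi/10$. Since $\phi$ is decreasing in $|t|$, we also have $\phi(\tau/40)\leq20\chi/\tau$. It follows that
\[
\dot\phi(0)\leq\alpha T\int\phi^2\leq b\Bigl(\frac{\phi(0)}{10}+\frac{20\chi}\tau\Bigr),
\]
and so $\phi(0)\preceq\chi/\tau$ by \eqref{eq:scales}.

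Finally, distribute the weight $\langle y\rangle^P$ over the three factors of $H$ as in the proof of \eqref{eq:algebra}, and bound an unweighted copy of $G$ using $\phi(0)$. This gives $\sum_x\langle y\rangle^PH(y)\preceq b\chi/\tau$. Since $\langle y\rangle$ decreases with $\ell$, integrating $\dot G\leq H$ and using \eqref{eq:scales} yields $\|G\|\preceq\chi$.
\end{proof}

Since $G$ is monotone in $|t|$, its total variation in time, summed over $x$, is $2\phi(0)$. The total variation of $D_r$ is $O(1/r)$. We thus have the regularity estimates
\begin{equation}\label{eq:reg}
\hat G(k,\omega)\preceq\frac\chi{1+\tau|\omega|},\qquad\int|D_r*G(y'+y)-D_r*G(y')|\,dy'\preceq\chi|y|_\ell .
\end{equation}

\subsection{The linearized flow}

Let $K=K_{s,\ell}$ be the convolution exponential of $\int_s^\ell\dot{\mathsf J}_u*G_u\,du$. It is a positive measure of mass $\rho$. We write $K^{\otimes n}f$ for the convolution of $f$ with $K$ in every argument. A solution of $\dot f=\cA f+F$ satisfies Duhamel's formula
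\begin{equation}\label{eq:duhamel}
f_\ell=K_{s,\ell}^{\otimes n}f_s+\int_s^\ell K_{u,\ell}^{\otimes n}F_u\,du .
\end{equation}
The next lemma shows that, to leading order, $K^{\otimes n}f$ depends only on $\bar f$.

\begin{lemma}[Contraction]\label{lem:K}
Under \eqref{eq:R} we have $\|K^{\otimes n}f\|_\ell\preceq\rho^n\bigl(|\bar f|+\rho^{-1/5}\|f\|_s\bigr)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:K}]
All weights are taken at scale $\ell$. The measure $K/\rho$ is a compound Poisson law. For $p\geq1$, the $p$th moment of $|y|_\ell$ under its L\'evy measure is $O_p(\int b_u\rho_{u,\ell}^{-0.49}du)=O_p(1)$, by Lemma~\ref{lem:G} and \eqref{eq:scales}. Hence $\int\langle y\rangle^pK\preceq_p\rho$.

The measure $K$ is the sum of a unit point mass at the origin and the function
\[
K'=\int_s^\ell\dot{\mathsf J}_u*G_u*K_{s,u}\,du .
\]
From this formula, Lemma~\ref{lem:G} and \eqref{eq:reg} we obtain
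\[
\|K'\|_\ell\preceq\int_s^\ell b_u\rho_{s,u}\frac{\tau_\ell}{\tau_u}\,du\preceq\rho,\qquad
\int|K'(\cdot+y)-K'|\preceq\int_s^\ell b_u\rho_{s,u}|y|_u\,du\preceq\rho^{0.51}|y|_s .
\]
By Cauchy--Schwarz, it follows that if $|y|_\ell\leq1$ then
\begin{equation}\label{eq:modulus}
\int\langle y'\rangle^P|K'(y'+y)-K'(y')|\,dy'\preceq\rho^{4/5}|y|_s^{1/2}.
\end{equation}

Write $f=f_1+f_2$, where $f_1$ is the restriction of $f$ to tuples of diameter at most $1$ at scale $\ell$. By \eqref{eq:scales},
\[
|\bar f_2|\preceq\|f_2\|_\ell\preceq\rho^{0.51(n-1)-0.49P}\|f\|_s\leq\rho^{-1}\|f\|_s .
\]
The moment bounds on $K$ give $\|K^{\otimes n}f_2\|_\ell\preceq\rho^n\|f_2\|_\ell$, which is of the required order.

To treat $f_1$, expand each copy of $K$ into the point mass and $K'$. Consider a term in which $m\geq1$ arguments receive the point mass. Bound the $n-m$ copies of $K'$ using $\|K'\|_\ell$, and integrate $f_1$ over the corresponding times. This shows that the norm of the term is at most a constant times
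\[
\rho^{n-m}(\tau_\ell/\tau_s)^{m-1}\|f\|_s\leq\rho^{n-1}\|f\|_s .
\]

The remaining term is $\int f_1(Y')\Sigma(Y-Y')\,dY'$, where the first point of $Y'$ is fixed at $0$ and $\Sigma(Y)=\int\prod_iK'(y_i-y)\,dy$. We can bound the norm of such a star by the weighted integral of any one leg times the norms of the other legs. This gives $\|\Sigma\|_\ell\preceq\rho^n$. Translating one leg at a time and using \eqref{eq:modulus}, it also gives
\[
\|\Sigma(\cdot-Y')-\Sigma\|_\ell\preceq\rho^{n-1/5}\max_i|y'_i|_s^{1/2}
\]
for $Y'$ in the support of $f_1$. The remaining term therefore differs from $\bar f_1\Sigma$ by a function of norm $O(\rho^{n-1/5}\|f\|_s)$.
\end{proof}

\subsection{Higher Ursell functions}

\begin{proof}[Proof of Proposition~\ref{prop:apriori}]
The claimed norm bounds hold at $\ell=0$, where all the functions are those of a single site and $v_n=\frac n2u_n$. Let $A$ be a large constant, and let $[0,\ell_2]\subseteq[0,\ell_1]$ be the maximal interval on which the bounds on $u_4$, $u_6$ and $v_4$ hold with implicit constant $A$.

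Integrate the equations for $G$, $u_4$ and $v_2$, and also integrate the equation for $G$ against $t^2$. By \eqref{eq:algebra} this gives $e_i\preceq Ag$ on $[0,\ell_2]$. We choose $g_0$ after $A$, so we may assume that \eqref{eq:R} holds. It now suffices to prove all the norm bounds on $[0,\ell_2]$ with constants independent of $A$, since continuity then forces $\ell_2=\ell_1$.

We begin with $u_4$. Let $\kappa_\ell=\|u_4\|_\ell/\bar u_4$, and let $\rho_0$ be a large constant. If $g_0$ is small enough then $\rho^4\bar u_{4,s}\leq2\bar u_{4,\ell}$ whenever $\rho=\rho_{s,\ell}\leq\rho_0$. Since $0\leq u_{4,\ell}\leq K^{\otimes4}u_{4,s}$, Lemma~\ref{lem:K} gives
\[
\kappa_\ell\leq C(1+\rho^{-1/5}\kappa_s)\qquad\text{whenever }\rho\leq\rho_0 .
\]
Choose $\rho_0$ so that $C\rho_0^{-1/5}\leq1/2$. Iterating the inequality shows that $\kappa_\ell\preceq1$. The same argument, starting from $0\leq v_{2,\ell}\leq K^{\otimes2}v_{2,s}$, gives $\|v_2\|\preceq\bar v_2$.

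We treat the remaining functions in the order $u_6,u_8,v_4,v_6$. Let $f$ be one of them, let $n$ be its number of arguments, and let $N$ be the claimed bound on its norm. We have $\dot f\leq\cA f+F$, where $F$ is the sum of the product terms in its equation. By \eqref{eq:algebra} and the cases already treated, $\|F\|\preceq bN$. The logarithmic derivative of $N$ is within $b/10$ of $7b$, $10b$, $5b$ and $8b$ in the four cases, while $n=6,8,4,6$. Thus $\rho_{s,\ell}^nN_s\leq\rho_{s,\ell}^{-0.9}N_\ell$. By \eqref{eq:duhamel} and Lemma~\ref{lem:K},
\[
\|f\|_\ell\preceq\rho_{0,\ell}^nN_0+\int_0^\ell b_s\rho_{s,\ell}^nN_s\,ds\preceq N_\ell .\qedhere
\]
\end{proof}

\section{The flow of the coupling constants}\label{sec:loops}

We now compute the derivatives of the three quantities
\[
\Lambda=\frac{\bar u_4}{\chi^4},\qquad V=\frac{\bar v_2}{\chi^2},\qquad W=\frac{\tau^2}\chi .
\]
All three would be constant if the terms containing $\cL$ were absent. The quantity $V$ determines the susceptibility exponent. The quantity $W$ is the coefficient of $\omega^2$ in $1/\hat G(0,\omega)$ and determines the dynamical exponent.

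Let $\eta>0$ be small. We call a scale $\ell$ \textbf{near-critical} if $|\eps|$, $g$ and $|\theta-1|$ are at most $\eta$ throughout $[0,\ell]$, and we write
\[
\delta=g+|\theta-1|+|\eps|+e^{-\ell}.
\]

\begin{prop}[Flow of the coupling constants]\label{prop:flow}
There is a constant $\sB>0$ such that if $\eta$ is small enough then
\begin{align*}
\dot\Lambda/\Lambda&=-3\sB g\,(1+O(\delta^c)),\\
\dot V/V&=-\sB g\,(1+O(\delta^c)),\\
\dot W/W&=4I\sB^2g^2(1+O(\delta^c))+O(ge^{-c\ell})
\end{align*}
at every near-critical scale. The implicit constants do not depend on $\eta$.
\end{prop}

All scales in the rest of this section are near-critical. Proposition~\ref{prop:apriori} gives
\begin{equation}\label{eq:gtheta}
\dot g/g=\tfrac32b-1+O(bg),\qquad\frac d{d\ell}(\theta^{-1}-1)=\alpha(\theta^{-1}-1+e_1).
\end{equation}
In particular $|\dot g/g|\preceq\eta$, and $\delta_s\preceq e^{C(\ell-s)}\delta_\ell$ for $s\leq\ell$.

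\subsection{Approximation by trees}

Define the functions $\sS$, $\sS'$ and $\sT$ by
\[
\hat\sS=\prod_{i=1}^4\hat G(p_i),\qquad\hat\sS'=\hat\sS\sum_{i=1}^4\hat G(p_i),\qquad\hat\sT=\prod_{i=1}^6\hat G(p_i)\sum\hat G(p_j+p_{j'}+p_{j''}),
\]
where the last sum runs over the ten partitions of six indices into two triples. Thus $\sS$ is a star with four legs, and $\sT$ is a sum of trees with two vertices of degree four.

\begin{lemma}\label{lem:trees}
Each of the differences
\[
R=u_4-\Lambda\sS,\qquad v_2-V\,G*G,\qquad u_6-\Lambda^2\sT,\qquad v_4-V\Lambda\sS'
\]
has norm $O((g+e^{-c\ell})N)$, where $N$ is the bound of Proposition~\ref{prop:apriori} on the corresponding function $u_n$ or $v_n$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:trees}]
Let $\sS^{\cL}$ be the sum of the four stars obtained from $\sS$ by replacing one leg with $\cL u_4$. Then $\dot\sS=\cA\sS-\sS^{\cL}$, and so
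\begin{equation}\label{eq:source}
\dot R=\cA R+F,\qquad F=-\cL u_6+\Lambda\sS^{\cL}-\dot\Lambda\sS .
\end{equation}
By the definition of $\Lambda$ we have $\bar R=0$ at every scale, and hence $\bar F=0$. Proposition~\ref{prop:apriori} and \eqref{eq:algebra} give $\|F\|\preceq g\bar u_4$. By \eqref{eq:duhamel} and Lemma~\ref{lem:K},
\[
\frac{\|R\|_\ell}{\bar u_4}\preceq\rho_{0,\ell}^{-0.19}+\int_0^\ell\rho_{s,\ell}^{-0.19}g_s\,ds\preceq e^{-c\ell}+g_\ell ,
\]
where we used $b\geq1/2$ and $|\dot g/g|\preceq\eta$. The second difference also has integral zero, and it solves $\dot f=\cA f+F'$ with $\|F'\|\preceq g\bar v_2$. The same argument therefore applies to it.

For the other two differences, differentiate the diagrams line by line. Up to errors of norm $O(gN)$ we obtain
\[
\frac d{d\ell}(\Lambda^2\sT)=\cA(\Lambda^2\sT)+\tfrac12(\Lambda\sS)\bullet(\Lambda\sS),\qquad
\frac d{d\ell}(V\Lambda\sS')=\cA(V\Lambda\sS')+(V\,G*G)\bullet(\Lambda\sS).
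\]
Subtract these equations from those for $u_6$ and $v_4$. By the first two cases, each difference solves $\dot f=\cA f+F'$ with $\|F'\|\preceq(g+e^{-c\ell})N$. We conclude using \eqref{eq:duhamel}, Lemma~\ref{lem:K} and the inequality $\rho^nN_s\leq\rho^{-0.9}N_\ell$.
\end{proof}

\subsection{The shape of the two-point function}

When working near a fixed scale $\ell$ we use \textbf{natural units}. We divide lengths by $r_\ell$ and times by $\tau_\ell$, give each lattice site mass $1/r_\ell$, and multiply the spin by $(r_\ell\tau_\ell/\chi_\ell)^{1/2}$. The flow equations keep their form. At scale $\ell$ we then have $\chi=r=\tau=W=1$, $\Lambda=g$ and $T=\theta$.

For $u\in\R$ define $\cG_u$ on $\R^2$ by
\[
\hat\cG_u(k,\omega)=\frac1{\omega^2+m_u(k)^2},\qquad m_u(k)^2=e^{-2u/3}+\frac23\int_{-\infty}^ue^{-2s/3}\frac{e^{2s}k^2}{1+e^{2s}k^2}\,ds .
\]
This is the Green function of a killed L\'evy process, so it is non-negative. The function $\cH_u=\partial_u\cG_u$ is also non-negative, since
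\begin{equation}\label{eq:limit}
\hat\cH_u=\frac23\,\frac{e^{-2u/3}}{1+e^{2u}k^2}\,\hat\cG_u^2 .
\end{equation}

\begin{lemma}\label{lem:shape}
In natural units at scale $\ell$, we have $|\hat G_{\ell+u}(p)-\hat\cG_u(p)|\preceq(1+|p|)^4\delta^c$ whenever $-c\log(1/\delta)\leq u\leq0$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:shape}]
Let $M=c\log(1/\delta)$, which is at most $\ell$. For $-M\leq u\leq0$, both $\chi_{\ell+u}$ and $\tau_{\ell+u}^2$ equal $e^{2u/3}+O(e^{CM}\delta)$ by \eqref{eq:rates}. We have $|\widehat{\cL u_4}|\preceq g\chi$, and in the original units $\hat D_r(k/r)=(1+k^2)^{-1}+O(1/r)$. Therefore $\hat G_{\ell+u}(p)$ satisfies the Riccati equation \eqref{eq:limit} up to an additive error $O(e^{CM}\delta)$.

By Taylor's theorem and the moment bounds of Lemma~\ref{lem:G}, both $\hat G_{\ell-M}(p)$ and $\hat\cG_{-M}(p)$ are equal to
\[
e^{-2M/3}(1-e^{-2M/3}\omega^2)+O\bigl((1+|p|)^4(e^{-2M}+e^{CM}\delta)\bigr).
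\]
Both functions are at most $e^{2u/3}+O(e^{CM}\delta)$ on the whole interval, so Gr\"onwall's lemma amplifies their difference by a factor $O(e^{4M/3})$. The difference is thus $O((1+|p|)^4(e^{-2M/3}+e^{CM}\delta))$, which proves the claim if $c$ is small enough.
\end{proof}

For $-M\leq u\leq0$, the estimate \eqref{eq:reg} also provides the integrable majorant
\begin{equation}\label{eq:majorant}
\hat H_{\ell+u}(k,\omega)\preceq\frac{e^{CM}}{(1+k^2)(1+\omega^2)}.
\end{equation}

\subsection{One and two loops}

The constants that will arise are
\[
\sB=\int\cH_0\,\cG_0\,dy\qquad\text{and}\qquad\sC=\frac14\int t^2\,\cH_0\,\cG_0^2\,dy .
\]

\begin{lemma}\label{lem:constants}
We have $0<\sB<\infty$ and $\sC=4I\sB^2$.
\end{lemma}

We first use this lemma to prove the proposition.

\begin{proof}[Proof of Proposition~\ref{prop:flow}]
Let $\mathsf t=\frac12H(0)$, and let $B$ be the Fourier transform of the pointwise product $HG$. Joining two legs of each diagram gives the exact identities
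\begin{align*}
\widehat{\cL\sS}(p)&=\mathsf t\,\hat G(p)^2,\\
\overline{\cL\sS'}&=\chi^2\bigl(2\mathsf t\chi+B(0)\bigr),\\
\widehat{\cL\sT}&=\hat\sS\Bigl(\mathsf t\sum_{i=1}^4\hat G(p_i)+\sum_{j=2}^4B(p_1+p_j)\Bigr).
\end{align*}
In the last identity, the first sum comes from the four trees in which the two joined legs share a vertex, and the second from the other six trees.

\medskip
\noindent\textbf{One loop.} Substitute the approximations of Lemma~\ref{lem:trees} into \eqref{eq:source}. The terms containing $\mathsf t$ cancel. The condition $\bar F=0$ then gives
\[
\dot\Lambda/\Lambda=-3\Lambda B(0)+O(g\delta^c),
\]
and we obtain
\begin{equation}\label{eq:F0}
\|F-F^0\|\preceq g\delta^c\bar u_4,\qquad\text{where }\hat F^0=-\Lambda^2\hat\sS\sum_{j=2}^4\bigl(B(p_1+p_j)-B(0)\bigr).
\end{equation}
In the same way,
\[
\frac{\dot V}V=-\frac{\overline{\cL v_4}}{\bar v_2}+\frac{2\,\overline{\cL u_4}}\chi=-\Lambda B(0)+O(g\delta^c).
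\]

In natural units, $\Lambda B(0)=g(2\pi)^{-2}\int\hat H\hat G\,dp$. Use Lemma~\ref{lem:shape} when $|p|$ is at most a small power of $1/\delta$, and \eqref{eq:majorant} otherwise. This shows that $\Lambda B(0)=g(\sB+O(\delta^c))$, which proves the first two estimates.

\medskip
\noindent\textbf{Two loops.} We continue to use natural units at scale $\ell$. The first equation of \eqref{eq:uflow} can be written
\[
\frac d{d\ell}\frac1{\hat G(0,\omega)}=-\alpha T+\Lambda\mathsf t+\frac{\widehat{\cL R}(0,\omega)}{\hat G(0,\omega)^2}.
\]
Only the last term depends on $\omega$. Hence $\dot W=\Phi(R)$, where
\[
\Phi(f)=\frac12\frac{\partial^2}{\partial\omega^2}\,\frac{\widehat{\cL f}(0,\omega)}{\hat G(0,\omega)^2}\bigg|_{\omega=0}\qquad\text{satisfies}\qquad|\Phi(f)|\preceq\|f\|.
\]
In particular $|\dot W|\preceq g(g+e^{-c\ell})$ by Lemma~\ref{lem:trees}, so we may assume that $\delta$ is small.

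Let $M$ be a sufficiently small multiple of $\log(1/\delta)$, and apply \eqref{eq:duhamel} to \eqref{eq:source} on $[\ell-M,\ell]$. By Lemmas~\ref{lem:K} and~\ref{lem:trees}, the term $K^{\otimes4}R_{\ell-M}$ has norm $O(g^2e^{-cM}+ge^{-c\ell})$.

In the integral term we make three replacements. We replace $F_s$ by $F^0_s$ using \eqref{eq:F0}, we replace $\Lambda_s$ by $g$, and we replace each external leg $K_{s,\ell}*G_s$ by $G_\ell$. For the last replacement, note that
\[
K_{s,\ell}*G_s-G_\ell=\int_s^\ell K_{u,\ell}*(\cL u_4)_u\,du
\]
has norm $O(e^{CM}g)$. The total error has norm $O(g^2e^{CM}\delta^c)$. Thus, up to an error of norm $O(g^2\delta^c+ge^{-c\ell})$, the function $R$ has Fourier transform
\[
-g^2\,\hat\sS\int_{\ell-M}^\ell\ \sum_{j=2}^4\bigl(B_s(p_1+p_j)-B_s(0)\bigr)\,ds .
\]

To apply $\cL$, set $(p_1,\dots,p_4)=(p,-p,q,-q)$ and integrate over $q$. The two terms $B_s(p\pm q)$ contribute equally, and the remaining terms are annihilated by $\Phi$. We obtain
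\begin{equation}\label{eq:sunset}
\dot W=\frac{g^2}2\int_{-M}^0\int t^2\,H_\ell\,H_{\ell+u}\,G_{\ell+u}\,dy\,du+O(g^2\delta^c+ge^{-c\ell}).
\end{equation}

The Fourier transform of $H_\ell H_{\ell+u}G_{\ell+u}$ is a constant multiple of $\hat H_\ell*\hat H_{\ell+u}*\hat G_{\ell+u}$. By Lemma~\ref{lem:shape} and \eqref{eq:majorant}, on the unit ball it differs from the Fourier transform of $\cH_0\cH_u\cG_u$ by $O(e^{CM}\delta^c)$. Both transforms have fourth derivatives in $\omega$ bounded by $O(e^{CM})$. Their second derivatives at the origin therefore also differ by $O(e^{CM}\delta^c)$, with a smaller $c$. So we may replace the integrand in \eqref{eq:sunset} by $t^2\cH_0\cH_u\cG_u$.

By scaling, $\int t^2\cH_0\cH_u\cG_u\,dy\preceq e^{2u/3}$ for $u\leq0$, so we may also extend the integral to $u=-\infty$. Since $\int_{-\infty}^0\cH_u\cG_u\,du=\frac12\cG_0^2$, we conclude that $\dot W=\sC g^2+O(g^2\delta^c+ge^{-c\ell})$. The claim follows from Lemma~\ref{lem:constants}.
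\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:constants}]
We have $\cG_u(x,t)=e^{-2u/3}\cG_0(e^{-u}x,e^{-u/3}t)$, and the same relation holds for $\cH$. Substituting $(x,t)=(e^{-u}x',\pm e^{-u/3})$ gives
\begin{align*}
\sB&=\frac23\iint(\cH_u\cG_u)(x',1)\,du\,dx'=\frac13\int\cG_\infty(x,1)^2\,dx,\\
\sC&=\frac16\iint(\cH_u\cG_u^2)(x',1)\,du\,dx'=\frac1{18}\int\cG_\infty(x,1)^3\,dx .
\end{align*}
The spatial Fourier transform of $\cG_\infty(\cdot,1)$ is $e^{-m}/2m$, where $m=m_\infty(k)=a|k|^{1/3}$ for a constant $a>0$. By Plancherel's theorem,
\[
\int\cG_\infty(x,1)^2\,dx=\frac1{2\pi}\int\frac{e^{-2m}}{4m^2}\,dk=\frac3{8\pi a^3}.
\]

The cubic integral is an integral over the plane $k_1+k_2+k_3=0$. This plane splits into six sectors. In each of them the $|k_i|$ are $k$, $sk$ and $(1-s)k$ in some order, and the area element is $k\,dk\,ds$. Hence
\[
\int\cG_\infty(x,1)^3\,dx=\frac6{4\pi^2}\int_0^1\!\!\int_0^\infty\frac{e^{-ak^{1/3}(1+s^{1/3}+(1-s)^{1/3})}}{8a^3(s(1-s))^{1/3}}\,dk\,ds=\frac{9I}{8\pi^2a^6}.
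\]
Thus $\sB=1/(8\pi a^3)$ and $\sC=I/(16\pi^2a^6)=4I\sB^2$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

Let $w=\theta^{3/2}/g=rT^{3/2}W^{1/2}/\Lambda$. The logarithmic derivative of $rT^{3/2}$ is $-\eps$, so Proposition~\ref{prop:flow} gives
\begin{equation}\label{eq:w}
\dot w=-\eps w+3\sB\,(1+O(\delta^c))
\end{equation}
at near-critical scales. We now fix $\eta$ so small that the factor $1+O(\delta^c)$ lies in $[1/2,2]$ whenever $\delta\leq4\eta$. From here on, constants may depend on $\eta$. We take $1/L_0$ and $\eps_0$ much smaller than $\eta$.

Let $\lambda\in(1-\eta,1+\eta]$ satisfy $\lambda<\lambda_c$, and let $\ell_*$ be the first scale at which $|\theta-1|=\eta$. This scale is finite, since $\theta\leq T\chi(\lambda)\to0$.

We claim that
\begin{equation}\label{eq:gsmall}
g\preceq L^{-1}+|\eps|\qquad\text{on }[0,\ell_*].
\end{equation}
Indeed, consider the initial interval of scales on which $g\leq\eta$. By \eqref{eq:gtheta}, $g\asymp1/L$ up to the scale $\ell_0=\log(1/\eta)$. After that scale $\delta\leq4\eta$, and \eqref{eq:w} shows that $w$ increases whenever $|\eps|w<\sB$. Thus the bound holds on this interval, $g$ never reaches $\eta$, and every scale up to $\ell_*$ is near-critical.

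\subsection{The end of the near-critical flow}

\begin{lemma}\label{lem:exit}
If $L_0$ is large enough and $\eps_0$ is small enough, then $\theta_{\ell_*}=1-\eta$. In particular $\lambda_c\leq1+\eta$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:exit}]
Suppose that $\theta_{\ell_*}=1+\eta$, and use natural units at scale $\ell_*$. Let $\psi_u(k)$, for $u\geq0$, solve the equation for $\hat G_{\ell_*+u}(k,0)$ with the term $\cL u_4$ deleted and with the same initial value. Then
\[
1/\psi_u(0)=1-(1+\eta)(1-e^{-\alpha u}),
\]
which vanishes at a bounded value of $u$. Before this value we have $0\leq\psi_u(k)\leq\psi_u(0)$. Lemma~\ref{lem:G} also gives $1/\psi_u(k)-1/\psi_u(0)\preceq k^2$ for $|k|\leq c$. Given a large constant $Q$, choose $u_1$ with $\psi_{u_1}(0)=4Q$. Then $\psi_{u_1}(k)\geq2Q$ for $|k|\leq cQ^{-1/2}$.

We next compare $\psi$ with the true solution. Let
\[
N=\sup_t\sum_x\iint u_4(0,(x,t),y_3,y_4)\,dy_3\,dy_4 .
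\]
At scale $\ell_*$ we have $N\preceq g_{\ell_*}$. At all scales, $|\widehat{\cL u_4}|\preceq TN/r$, and $N$ grows at rate at most $4b$ because $\dot u_4\leq\cA u_4$. Hence the deleted term is $O_Q(g_{\ell_*})$ as long as $u\leq u_1$ and $\chi\leq5Q$. By Gr\"onwall's lemma and \eqref{eq:gsmall}, if $1/L_0$ and $\eps_0$ are small in terms of $Q$ then
\[
\hat G_{\ell_*+u_1}(k,0)\geq Q\qquad\text{for }|k|\leq cQ^{-1/2}.
\]

Since $\hat G\geq0$, it follows that $\int e^{-|x|}G_{\ell_*+u_1}(y)\,dy\succeq Q^{1/2}$. The two-point function increases with the scale, so \eqref{eq:IR} bounds the same integral by a constant. This is a contradiction if $Q$ is large enough. Applying this argument with $\lambda=1+\eta$, for which $\ell_*=0$, shows that $\lambda_c\leq1+\eta$.
\end{proof}

We mark quantities evaluated at scale $\ell_*$ with a star.

\begin{lemma}\label{lem:compare}
For $1-\eta<\lambda<\lambda_c$ we have
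\[
\chi(\lambda)\asymp e^{\alpha\ell_*},\qquad\Delta(\lambda)^{-2}\asymp W_*\chi(\lambda),\qquad\chi_4(\lambda)\asymp\Lambda_*\chi(\lambda)^4\asymp\frac{g_*r_*\chi(\lambda)^2}{\Delta(\lambda)} .
\]
Moreover, $\partial_\lambda(\lambda\chi_\ell)\asymp V_*\chi(\lambda)^2$ for all $\ell\geq\ell_*$, and $\xi(\lambda)\asymp r_*$ when $\ell_*$ is large enough.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:compare}]
Since $e_1\geq0$, we always have $\dot\theta\leq\alpha\theta(\theta-1)$. Hence $\theta$ decreases exponentially after $\ell_*$, and $\int_{\ell_*}^\infty b\preceq1$. By \eqref{eq:gtheta} and \eqref{eq:gsmall}, $g$ also decreases after $\ell_*$. Thus Proposition~\ref{prop:apriori} applies at all scales, and each of $\chi$, $\tau$, $\bar u_4$ and $\bar v_2$ changes by a bounded factor after $\ell_*$. This proves the claims about $\chi$, $\chi_4$ and the derivative, using monotone convergence as $\ell\to\infty$.

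The bounds on the time moments in Lemma~\ref{lem:G} pass to the limit and give $\Delta\geq1/(\sqrt2\,\tau_\infty)$. The spectral representation gives $\Delta\leq1/\tau_\infty$. This proves the claim about the gap.

The lower bound on $\xi$ follows from \eqref{eq:IR}. For the upper bound, choose a constant $M$ such that $\chi_{\ell_*+M}\geq\frac34\chi(\lambda)$, and apply Markov's inequality and Lemma~\ref{lem:G} at scale $\ell_*+M$.
\end{proof}

\subsection{Solving the flow equations}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:log}]
We have $1\leq\lambda_c\leq1+\eta$. As $\lambda\uparrow\lambda_c$ the susceptibility diverges, so $\ell_*\to\infty$. Lemma~\ref{lem:compare} then gives $\chi\asymp_L\xi^\alpha$.

Solve the second equation of \eqref{eq:gtheta} backwards from $\ell_*$. Since $g$ varies slowly, this gives $|\theta-1|\preceq g+e^{-\alpha(\ell_*-\ell)}$. Therefore
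\begin{equation}\label{eq:delta}
\delta\preceq g+|\eps|+e^{-\ell}+e^{-\alpha(\ell_*-\ell)}\qquad\text{for }0\leq\ell\leq\ell_* .
\end{equation}
Any positive power of the last two terms has bounded integral over $[0,\ell_*]$.

In each case below we bound $V_*$ in terms of $\chi(\lambda)$. Integrating the estimate on $\partial_\lambda(\lambda\chi_\ell)$ in Lemma~\ref{lem:compare} and letting $\ell\to\infty$ turns these bounds into differential inequalities for $\lambda\chi(\lambda)$, valid almost everywhere.

\medskip
\noindent\textbf{Case 1: $\eps>0$.} By \eqref{eq:w}, we have $w\asymp1/\eps$ beyond a scale depending only on $L$ and $\eps$. Inserting this into \eqref{eq:delta} and solving \eqref{eq:w} again, we find that
\[
w=\frac{3\sB}\eps\,(1+O(\eps^c))\qquad\text{for }O_{L,\eps}(1)\leq\ell\leq\ell_* .
\]
Since $g=w^{-1}(1+O(\delta))$, integrating Proposition~\ref{prop:flow} gives
\begin{align*}
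\log V_*&=-\Bigl(\frac\eps3+O(\eps^{1+c})\Bigr)\ell_*+O_{L,\eps}(1),\\
\log W_*&=\Bigl(\frac{4I}9\eps^2+O(\eps^{2+c})\Bigr)\ell_*+O_{L,\eps}(1).
\end{align*}

By Lemma~\ref{lem:compare}, $\log\xi=\ell_*+O_L(1)$ and $2\log(1/\Delta)=\alpha\ell_*+\log W_*+O(1)$. This proves \eqref{eq:z}. Since $3\alpha=2+O(\eps)$, we also have
\[
\partial_\lambda(\lambda\chi)=\chi^{2-\eps/2+O(\eps^{1+c})}
\]
for $\lambda$ close enough to $\lambda_c$. Integrating from $\lambda$ to $\lambda_c$ proves \eqref{eq:gamma}. The hyperscaling relation follows from Lemma~\ref{lem:compare}, since $g_*\asymp\eps$.

\medskip
\noindent\textbf{Case 2: $\eps=0$.} In this case constants may depend on $L$. By \eqref{eq:w} we have $w\asymp1+\ell$. Using \eqref{eq:delta} and \eqref{eq:w} once more gives $w=3\sB\ell+O((1+\ell)^{1-c})$. Thus $g^2$ and $g\delta^c$ have bounded integrals over $[0,\ell_*]$, and
\[
\int_0^{\ell_*}3\sB g\,d\ell=\log\ell_*+O(1).
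\]
It follows that $\Lambda_*\asymp\ell_*^{-1}$, $V_*\asymp\ell_*^{-1/3}$ and $W_*\asymp1$. By Lemma~\ref{lem:compare},
\[
\chi_4\asymp\frac{\chi^4}{\log\chi},\qquad\Delta\asymp\chi^{-1/2},\qquad\partial_\lambda(\lambda\chi)\asymp\frac{\chi^2}{(\log\chi)^{1/3}} .
\]
Integrating the last estimate gives $\lambda_c-\lambda\asymp\chi^{-1}(\log\chi)^{1/3}$, and the claims follow.

\medskip
\noindent\textbf{Case 3: $\eps<0$.} By \eqref{eq:w} we have $\dot w\geq|\eps|w$ for $\ell_0\leq\ell\leq\ell_*$, so $\int_0^{\ell_*}g\,d\ell=O_{L,\eps}(1)$. Hence $\Lambda_*$, $V_*$ and $W_*$ are bounded above and below by positive constants depending on $L$ and $\eps$. Lemma~\ref{lem:compare} gives $\chi_4\asymp\chi^4$, $\Delta\asymp\chi^{-1/2}$ and $\partial_\lambda(\lambda\chi)\asymp\chi^2$. Integrating the last estimate completes the proof.
\end{proof}

\end{document}
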